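\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[letterpaper,margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\D{\partial}
\def\eps{\epsilon}
\def\cB{{\mathcal B}}
\def\cL{{\mathcal L}}
\def\cR{{\mathcal R}}
\def\la{\langle}
\def\ra{\rangle}
\def\per{{\rm per}}
\def\far{{\rm far}}
\def\near{{\rm near}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Corner formation for SQG fronts]{Corner formation and global self-similar dynamics for the surface quasi-geostrophic front equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{SQG front equation, corner singularity, self-similar solution, asymptotic stability}
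\subjclass{35Q35}

\begin{abstract}
We prove that a surface quasi-geostrophic (SQG) front which is a smooth graph of arbitrarily small slope can form a corner in finite time. For every small angle we construct a self-similar solution which is smooth for $t\neq0$ and equals the corner at $t=0$. Its curvature is not square integrable at spatial infinity. Such solutions were previously known only for generalized SQG equations with a much more singular velocity. We also show that they govern the long time dynamics: a small smooth front whose two ends point in different directions exists globally, and converges to the self-similar solution with the same angle. In particular, all small roundings of a corner select the same evolution.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The surface quasi-geostrophic (SQG) equation
\begin{equation}\label{rawSQG}
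\Theta_t+u\cdot\nabla\Theta=0,\qquad u=(-\Delta)^{-\frac12}\nabla^\perp\Theta,
\end{equation}
describes the temperature on the boundary of a rapidly rotating stratified fluid. It is the case $\alpha=1$ of the generalized SQG family $u=(-\Delta)^{-\alpha/2}\nabla^\perp\Theta$, $\alpha\in(0,2]$, in which $\alpha=2$ is the Euler equation.

A front is a solution taking two constant values, separated by a graph $y=\varphi(t,x)$. We normalize the jump to be $2\pi$, and we allow the two ends of the front to point in different directions. After a rotation their slopes are $\pm m$, and we assume that $\varphi_x-m\sgn x\in L^2$. The velocity integral contains a uniform horizontal drift which diverges logarithmically. Removing it, as in Hunter-Shu \cite{HS}, gives the front equation
\begin{equation}\label{SQG}
\D_t\varphi(x)=\lim_{\Lambda\to\infty}\left(\int_{|y|<\Lambda}\frac{\varphi_x(x)-\varphi_x(x+y)}{\sqrt{y^2+(\varphi(x+y)-\varphi(x))^2}}\,dy-2c(\log\Lambda+\gamma)\varphi_x(x)\right).
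\end{equation}
Here $c=(1+m^2)^{-1/2}$ and $\gamma$ is Euler's constant. For $m=0$ this is the equation studied in \cite{HSZ,AA}, with linear part $2\log|D|\D_x\varphi$. It is invariant under $(t,x)\mapsto(-t,-x)$ and under the scaling
\begin{equation}\label{scaling}
\varphi_{[h]}(t,x)=h^{-1}\varphi\big(ht,h(x+2ct\log h)\big),
\end{equation}
whose generator is
\[
S\varphi=t\varphi_t+(x+2ct)\varphi_x-\varphi.
\]
The corner $m|x|$ is a scale invariant initial datum.

\medskip

The local theory for SQG fronts and patches goes back to Rodrigo \cite{Ro} and Gancedo \cite{Ga}. Small localized perturbations of a flat front were shown to be global by C\'ordoba-G\'omez-Serrano-Ionescu \cite{CGI} for $\alpha\in(0,1)$, and by Hunter-Shu-Zhang \cite{HSZ} for SQG. Ai-Avadanei \cite{AA} proved local well-posedness of \eqref{SQG} with $m=0$ for large data in $H^s$, $s>\frac52$, and global well-posedness for small localized data with $s>4$. In \cite{AA2} they lowered the exponents to $2$ and $3$. Their global result there requires $\varphi\in\dot H^{s_0}$ for some $s_0<1$. In all of these global results the slope decays to zero. A front with $m\neq0$ lies at the critical exponent $s_0=\frac32$, and its slope cannot decay.

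Corners are the singularities observed numerically for SQG patches, by C\'ordoba-Fontelos-Mancho-Rodrigo \cite{CFMR} and by Scott-Dritschel \cite{SD}. For velocities smoother than that of SQG, singularities were constructed for patches touching a wall \cite{KRYZ} or each other \cite{JZ}. The work closest to ours is that of G\'omez-Serrano-Pasquariello \cite{GP}. By a fixed point argument for the profile, they constructed smooth self-similar fronts which form a small corner, when $\alpha\in(0,\frac14)$ in our convention. Their range excludes SQG, and their theorem does not address stability.

Here we treat the SQG equation itself, and we obtain the self-similar solutions from the dynamics. The new results are:
\begin{itemize}
\item finite time corner formation from a smooth graph, for every small angle;
\item global well-posedness for small smooth fronts with $m\ne0$;
\item convergence of all these solutions to one self-similar solution, which depends only on $m$.
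\end{itemize}

\medskip

Our result on corner formation is the following.

\begin{theorem}\label{t:corner}
For every sufficiently small $m\neq0$ there is $\Phi_m\in C^\infty(\R)$, with
\[
\|\Phi_m'\|_{C^{1/2}}\lesssim|m|,\qquad \Phi_m'-m\sgn\in L^2,\qquad \Phi_m''\notin L^2,
\]
such that
\begin{equation}\label{ss}
\varphi^m(t,x)=|t|\,\Phi_m\Big(\frac xt-2c\log|t|\Big)
\end{equation}
is a classical solution of \eqref{SQG} for $t\neq0$. As $t\to0$, we have $\varphi^m\to m|x|$ locally uniformly and $\varphi^m_x\to m\sgn x$ for $x\ne0$. Moreover $|\varphi^m_{xx}(t,x(t))|\gtrsim_m|t|^{-1}$ along a curve $x(t)\to0$.
\end{theorem}

For the global result, call $\varphi_0\in C^\infty(\R)$ admissible if $\varphi_0-m|x|$ and its derivatives decay rapidly as $|x|\to\infty$. This condition is qualitative, and the estimates depend only on
\[
\|\varphi_0\|_X=|m|+\|\varphi_0''\|_{H^{200}}+\|x\varphi_0'-\varphi_0\|_{L^2}.
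\]
We make no attempt to optimize the Sobolev exponent. We write $[\,\cdot\,]_{1/2}$ for the H\"older seminorm, and set $\varphi^0=0$.

\begin{theorem}\label{t:gwp}
Let $\varphi_0$ be admissible with $\|\varphi_0\|_X\le\eps\ll1$. Then \eqref{SQG} has a global smooth solution with data $\varphi_0$, which satisfies
\begin{gather}
\|\varphi_{xx}\|_{H^{200}}+\|S\varphi\|_{L^2}\lesssim\eps\la t\ra^{C\eps^2},\label{main1}\\
\|\varphi_x\|_{L^\infty}\lesssim\eps,\qquad [\varphi_x]_{1/2}+\|\varphi_{xx}\|_{L^\infty}\lesssim\eps\la t\ra^{-1/2}.\label{main2}
\end{gather}
For $|t|\ge1$,
\begin{equation}\label{main3}
\|\varphi-\varphi^m\|_{L^2}\lesssim\eps|t|^{C\eps^2},\qquad \|\varphi_x-\varphi^m_x\|_{L^\infty}\lesssim\eps|t|^{-1/3}.
\end{equation}
\end{theorem}

The first bound in \eqref{main3} should be compared with the scale invariant size $|t|^{3/2}$. Applying \eqref{scaling} to it gives a selection principle for the evolution of a corner.

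\begin{corollary}
Let $\varphi_0$ be as in Theorem~\ref{t:gwp}, and let $h>0$. The solution $\varphi_{[1/h]}$ with the rounded corner $h\varphi_0(x/h)$ as data is global, and for $|t|\ge h$,
\[
\|\varphi_{[1/h]}-\varphi^m\|_{L^2}\lesssim\eps h^{3/2}(|t|/h)^{C\eps^2},\qquad
\|\D_x(\varphi_{[1/h]}-\varphi^m)\|_{L^\infty}\lesssim\eps(h/|t|)^{1/3}.
\]
\end{corollary}

Thus the limit $h\to0$ exists on both sides of the singular time and does not depend on the rounding.

As in \cite{GP}, the corner is assembled from short waves which arrive from infinity. Since $\Phi_m''\notin L^2$, Theorem~\ref{t:corner} is not a blow-up result in the Sobolev spaces of \cite{AA}. The argument in Section~\ref{s:tail} shows that this cannot be avoided for small self-similar profiles. We also do not solve the Cauchy problem for general data containing a corner.

\medskip

Corner solutions of this kind were found for the binormal flow by Guti\'errez-Rivas-Vega \cite{GRV}, see also \cite{BV}, and for the mKdV curve flow by Perelman-Vega \cite{PV}. Our general scheme is to estimate $S\varphi$ in $L^2$ through the linearized equation, and to remove the resulting loss by following the solution along rays. It comes from \cite{IT,AA}, and at the critical exponent from the work of Hayashi-Naumkin \cite{HN} and Harrop-Griffiths \cite{HG} on mKdV. We also use the tangent angle and arclength as variables, as in \cite{HLS,KL}.

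Two difficulties arise when $m\neq0$. First, the solution has critical size at every dyadic frequency between $t^{-1}$ and $1$, so a control norm which sums over frequencies loses a factor $\log t$. We control the energies by a pointwise square function instead. Second, the corner strains the front at a rate which is not integrable along rays, so the linear phase does not describe the outgoing waves. We therefore replace wave packet testing by a maximum principle for a localized energy, in which no phase appears. The strain enters this principle with a favorable sign: it stretches the side of the front which carries the waves.

Section~\ref{s:notation} introduces the square function. Section~\ref{s:angle} derives the equations for the tangent angle and for normal variations. Sections~\ref{s:energy} and~\ref{s:lwp} contain the energy estimates and the local theory. The global bounds are proved in Section~\ref{s:gwp}, and the self-similar solutions are obtained in Section~\ref{s:ss}.

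\section{Notation and preliminaries}\label{s:notation}

We write $\cL=\log|D|$. For $\lambda>0$, the projector $P_{\le\lambda}$ has a smooth even symbol, equal to $1$ for $|\xi|\le\lambda$ and to $0$ for $|\xi|\ge2\lambda$. We set $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}=\psi(D/\lambda)$. A bump symbol is one supported in $\frac12\le|\xi|\le2$, with uniform bounds on each derivative. If $P$ is convolution with a Schwartz kernel $K$ and $V$ is Lipschitz, then
\begin{equation}\label{comm}
[P,V]\D_s\theta(s)=-\int\D_{s'}\big(K(s-s')(V(s')-V(s))\big)\,(\theta(s')-\theta(s))\,ds'.
\end{equation}
We let $\theta_*$ be $\arctan m$ times a fixed smooth function equal to $\sgn s$ for $|s|\ge1$.

\subsection{The nonlinear terms}
For a real function $\theta$ and a base point $s$, put
\[
a(y)=\theta(s+y)-\theta(s),\qquad w(y)=\int_0^1e^{ia(\rho y)}\,d\rho,
\]
and define
\begin{equation}\label{qR}
q(\theta)=\int\frac{\sin a\,\im w}{|w|^3}\,\frac{dy}{y|y|},\qquad
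R(\theta)=\int\Big(a-\frac{\sin a\,\re w}{|w|^3}\Big)\frac{dy}{y|y|}.
\end{equation}
The factors multiplying $dy/(y|y|)$ are analytic functions of $a$, $\re w$ and $\im w$. They therefore have expansions
\begin{equation}\label{series}
\sum_j\int_{[0,1]^j}a(\rho_1y)\cdots a(\rho_jy)\,d\nu_j(\rho),
\end{equation}
with measures of total variation at most $C_0^j$. For $q$ the sum is over even $j\ge2$, and for $R$ it is over odd $j\ge3$. We always assume $|\theta|\le c_0$, where $c_0\ll C_0^{-1}$ is a fixed small constant. It then suffices to estimate the individual products, with constants polynomial in $j$.

\subsection{The square function}
Our control parameter is
\[
\cB(\theta)=\sup_s\int\frac{|\theta(s+y)-\theta(s)|^2}{y^2}\,dy.
\]
Hardy's inequality gives $\cB(\theta)\lesssim\|\theta_s\|_{L^2}^2$. Comparing $\theta(s)$ and $\theta(s')$ with the values in between gives $[\theta]_{1/2}^2\le4\cB(\theta)$.

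\begin{lemma}\label{l:square}
For $\rho_1,\rho_2\in[0,1]$ and $1\le p\le\infty$,
\begin{equation}\label{schur}
\Big\|\int\frac{a(\rho_1y)^2}{y^2}\,|g(s+\rho_2y)|\,dy\Big\|_{L^p_s}\le4\cB(\theta)\|g\|_{L^p}.
\end{equation}
Consequently,
\begin{gather}
\|q(\theta)\|_{L^\infty}\lesssim\cB(\theta),\qquad
\|R(\theta)-R(\tilde\theta)\|_{L^p}\lesssim(\cB(\theta)+\cB(\tilde\theta))\|\theta-\tilde\theta\|_{L^p},\label{Rlip}\\
[R(\theta)]_{1/2}\lesssim\cB(\theta)[\theta]_{1/2},\qquad
\|R(\theta)\|_{L^2}\lesssim(\cB(\theta)+m^2)\|\theta-\theta_*\|_{L^2}+|m|^3.\label{Rbounds}
\end{gather}
\end{lemma}

\begin{proof}
For $|\rho|\le1$ we have $\int|\theta(s+\rho y)-\theta(s)|^2y^{-2}dy\le\cB(\theta)$. This proves \eqref{schur} for $p=\infty$. For $p=1$, substitute $s'=s+\rho_2y$ and use
\[
|a(\rho_1y)|\le|\theta(s'+(\rho_1-\rho_2)y)-\theta(s')|+|\theta(s'-\rho_2y)-\theta(s')|.
\]
The other $p$ follow by interpolation, and \eqref{Rlip} follows from \eqref{series}. For \eqref{Rbounds}, take $\tilde\theta$ to be a translate of $\theta$, and then $\tilde\theta=\theta_*$, noting that $|R(\theta_*)|\lesssim|m|^3\la s\ra^{-1}$.
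\end{proof}

\section{The angle equation and the linearized equation}\label{s:angle}

Identify $\R^2$ with $\mathbb C$ and parametrize the front by arclength, $z=z(t,s)$. Write
\[
\tau=z_s=e^{i\theta},\qquad N=i\tau,\qquad \kappa=\theta_s,\qquad r=|z(s+y)-z(s)|.
\]
Then $z(s+y)-z(s)=y\,w\,\tau(s)$, so $r=|y||w|$ and
\begin{equation}\label{dr}
\D_y\frac1r=-\frac{\cos a\,\re w+\sin a\,\im w}{|w|^3\,y|y|}.
\end{equation}
We call the front regular if $\theta-\theta_*\in C_tH^\infty$ and if $\la s\ra^{5/4}\kappa$ is bounded in every $H^j$, locally in time. Define
\[
U(s)=\lim_{\Lambda\to\infty}\Big(2c(\log(c\Lambda)+\gamma)-\int_{|y|<\Lambda}\Big(\frac{\tau(s+y)}r-\frac{\tau(s)}{|y|}1_{|y|<e^{-\gamma}}\Big)dy\Big).
\]
An arc of length $\Lambda$ has horizontal extent $c\Lambda(1+o(1))$, so \eqref{SQG} says precisely that $N\cdot z_t=N\cdot U$. Equivalently, for some real function $V$,
\begin{equation}\label{zt}
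z_t=U-V\tau.
\end{equation}

\begin{proposition}\label{p:angle}
A regular solution of \eqref{zt} satisfies
\begin{equation}\label{angle}
\theta_t+V\theta_s=2\cL\theta_s+R(\theta),\qquad V_s=q(\theta).
\end{equation}
Conversely, a regular solution of \eqref{angle} and a choice of $z(0,0)$ determine a solution of \eqref{zt}.
\end{proposition}

\begin{proof}
The derivative of $\tau(s+y)/r$ in $s$, at fixed $y$, is
\[
\D_y\Big(\frac{\tau(s+y)}r\Big)+\tau(s+y)\frac{\re w}{|w|^3y|y|}.
\]
Since $r=|y|+O(|y|^3)$, the integral of the first term over $|y|>\varrho$ tends to $-2\kappa N$ as $\varrho\to0$. Hence
\[
U_s=\lim_{\varrho\to0}\Big(2(1-\gamma-\log\varrho)\kappa N-\int_{|y|>\varrho}(\tau\cos a+N\sin a)\frac{\re w}{|w|^3}\frac{dy}{y|y|}\Big).
\]
The tangential component equals $q$, by \eqref{dr} and because $\int_{|y|>\varrho}\D_y(1/r)\,dy\to0$. The normal component equals $2\cL\kappa+R$, because
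\[
\int_{|y|>\varrho}\frac{e^{i\xi y}-1}{y|y|}\,dy=2i\xi\big(1-\gamma-\log(|\xi|\varrho)\big)+o(1).
\]
Thus \eqref{angle} is the $s$ derivative of \eqref{zt}. For the converse, define $z(t,0)$ by imposing \eqref{zt} at $s=0$.
\end{proof}

Next consider a differentiable family $z^h$ of regular solutions with the same $m$, and write $\D_hz=nN+b\tau$. Differentiating in $s$ gives
\begin{equation}\label{variation}
\D_h\theta=n_s+b\kappa,\qquad b_s=\kappa n.
\end{equation}
The variation $v=\D_h\varphi$ of the graph satisfies $n=v\cos\theta$.

\begin{proposition}\label{p:lin}
Assume that $\la s\ra^{1/4}\D_h\theta$ is bounded in every $H^j$, locally in $(t,h)$, and that $n(0)\in L^2$. Then $n(t)\in H^\infty$, and
\begin{equation}\label{lin}
n_t+(Vn)_s=2\cL n_s-\D_s\int G(s,s')n(s')\,ds',\qquad G=\frac1{|z(s)-z(s')|}-\frac1{|s-s'|}.
\end{equation}
\end{proposition}

\begin{proof}
We have $v_x=(1+\varphi_x^2)(\D_h\theta-\kappa\,\D_hx/\cos\theta)$ and $|\D_hx|\lesssim\la s\ra$. So $\la x\ra^{1/4}v_x\in H^\infty$, and in particular $v_x\in L^{3/2}$. Write $\Delta f=f(x)-f(x+y)$. Differentiating \eqref{SQG} gives
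\[
v_t=\lim_{\Lambda\to\infty}\Big(\int_{|y|<\Lambda}\frac{\Delta v_x}r\,dy-2c(\log\Lambda+\gamma)v_x\Big)-\int\frac{\Delta\varphi_x\,\Delta\varphi\,\Delta v}{r^3}\,dy.
\]
The part $|y|\le1$ is in $L^2$, since $v_x\in H^1$. The rest is bounded by $\log(2+|x|)|v_x|+\la\cdot\ra^{-1}*|v_x|$, which is also in $L^2$. Hence $v(t)\in H^\infty$, and $v_t=\D_xJ$ with
\[
J=\lim_{\Lambda\to\infty}\Big(\int_{|y|<\Lambda}\frac{\Delta v}r\,dy-2c(\log\Lambda+\gamma)v\Big).
\]
In the variables $(t,s)$ this conservation law reads $n_t=\D_s(J+v\re z_t)$. By \eqref{zt},
\[
J+v\re z_t=\int\Big(\frac{n(s)}{|y|}1_{|y|<e^{-\gamma}}-\frac{n(s+y)}r\Big)dy-Vn.
\]
With $|y|$ in place of $r$, the integral equals $2\cL n$. This proves \eqref{lin}.
\end{proof}

\section{Energy estimates}\label{s:energy}

In these variables no normal form correction is needed.

\begin{proposition}\label{p:L2}
Under the hypotheses of Proposition~\ref{p:lin},
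\[
\Big|\frac d{dt}\|n\|_{L^2}^2\Big|\lesssim\cB(\theta)\|n\|_{L^2}^2.
\]
\end{proposition}

\begin{proof}
Since $\cL\D_s$ is skew-adjoint, $V$ is Lipschitz and $G$ is symmetric,
\[
\frac d{dt}\|n\|_{L^2}^2=-\int q\,n^2\,ds-\iint(\D_s+\D_{s'})G\;n(s)n(s')\,ds\,ds'.
\]
For $s'=s+y$,
\[
(\D_s+\D_{s'})G=-\frac{\re\big(\overline w(e^{ia}-1)\big)}{|w|^3y|y|}=O\Big(\frac1{y^2}\Big(a(y)^2+\int_0^1a(\rho y)^2d\rho\Big)\Big).
\]
Now apply Lemma~\ref{l:square}.
\end{proof}

For the higher norms we use $B(t)^2=\cB(\theta)+\|\kappa\|_{L^\infty}^2$.

\begin{proposition}\label{p:Hj}
If $\theta\in\theta_*+C_tH^\infty$ solves \eqref{angle} and $\|\kappa\|_{L^\infty}\le1$, then for each $j\ge0$,
\[
\Big|\frac d{dt}\|\kappa\|_{H^j}^2\Big|\lesssim_jB^2\|\kappa\|_{H^j}^2.
\]
\end{proposition}

\begin{proof}
Apply $\D_s^M$ to \eqref{angle}, with $1\le M\le j+1$. It suffices to bound $\D_s^MR$ and $\D_s^{l-1}q\,\D_s^{M-l}\kappa$, $1\le l\le M$, in $L^2$ by $B^2\|\kappa\|_{H^{M-1}}$.

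By \eqref{series}, these consist of integrals against $dy/(y|y|)$ of products of at least three factors. Each factor is either an increment $a(\rho y)$, or one of $d\ge1$ differentiated factors. The latter are derivatives of $\kappa$ or increments of such derivatives, and at most one of them is not an increment. The total number of derivatives falling on $\kappa$ is $M-d$.

If $d=1$, use \eqref{schur}. If $d\ge2$, use the Gagliardo-Nirenberg inequality in the form
\[
\Big\|\prod_{i=1}^d\D_s^{l_i}\kappa(\cdot+y_i)\Big\|_{L^2}\lesssim\|\kappa\|_{L^\infty}^{d-1}\|\kappa\|_{H^{l_1+\dots+l_d}}.
\]
On $|y|\ge1$ this suffices for $d\ge3$, and for $d=2$ we also use $|a|\lesssim B|y|^{1/2}$.

On $|y|\le1$ we must gain a factor $y^2$. An undifferentiated increment is $O(B|y|)$, and a differentiated one gains $|y|$ at the cost of one derivative. For $d=2$ we use one of each kind, and for $d\ge3$ two of the second kind. In both cases at most $M-1$ derivatives fall on $\kappa$.
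\end{proof}

\section{Local well-posedness}\label{s:lwp}

We fix the parametrization by requiring $V(t,0)=0$.

\begin{proposition}\label{p:lwp}
Let $\theta_0-\theta_*$ be a Schwartz function, with $|\theta_0|<c_0$. Then \eqref{angle} has a unique local regular solution. It can be continued as long as $\sup|\theta|\le c_0/2$ and $B\le1$. Proposition~\ref{p:lin} applies to the family \eqref{scaling}, and to the solutions arising from a segment of admissible data with the same $m$.
\end{proposition}

\begin{proof}
The function $f=\theta-\theta_*$ solves
\[
f_t+Vf_s-2\cL f_s=R(\theta)+(2\cL-V)\theta_*'.
\]
Its increments are $O(\min(|y|,1)\|f\|_{H^j})$ in $H^{j-1}$. Those of $\theta_*$ are $O(\min(|y|,1))$ in $W^{j,\infty}$ and $O(\min(|y|,|y|^{1/2}))$ in $H^j$. By \eqref{series}, for $j\ge2$ the maps
\[
f\mapsto R(\theta)\in H^j,\qquad f\mapsto q(\theta)\in H^{j-1},\qquad f\mapsto q(\theta)-q(\theta_*)\in L^1
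\]
are smooth on $H^j\cap\{|\theta|<c_0\}$, with derivatives bounded on bounded sets. The last map controls differences of $V$ in $L^\infty$.

So this is a transport equation with a skew-adjoint constant coefficient term. The usual iteration, with $V$ and $R$ frozen, is bounded in $H^j$ and contracts in $H^{j-1}$ for $j\ge3$. This gives existence and uniqueness, and on taking difference quotients, smooth dependence on parameters in $H^\infty$. Persistence of regularity and continuation follow from Proposition~\ref{p:Hj} and
\begin{equation}\label{fL2}
\frac d{dt}\|f\|_{L^2}\lesssim(1+\cB(\theta))(\|f\|_{L^2}+|m|).
\end{equation}

We turn to the weights. Both $g=\kappa$ and the derivative $g=\D_h\theta$ along a segment of data solve an equation
\[
g_t+Vg_s-2\cL g_s=R'(\theta)g+b_1\kappa,
\]
where $b_1$ is bounded together with its derivatives. By \eqref{series} and the unweighted bounds,
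\[
|\D_s^j(R'(\theta)g)|\lesssim\sum_{i\le j}\big(|\D_s^ig|+K*|\D_s^ig|\big),\qquad K\in L^1,\quad K(y)=O(y^{-2}).
\]
Let $\omega=(\la s\ra/\la s/\Lambda\ra)^\beta$, with $\beta\in\{\frac14,\frac54\}$. Convolution with $K$ is bounded on $L^2(\omega^2ds)$, uniformly in $\Lambda\ge1$. Indeed, $\omega(s)\lesssim\omega(s')$ when $|s|\le2|s'|+2$. On the remaining set the conjugated kernel is $O(\la s\ra^{\beta-2}\la s'\ra^{-\beta})$, which is square integrable there.

Away from the origin, the kernel of $\cL\D_s$ has the same bound as $K$. Its part near the origin is skew-adjoint, and its commutator with $\omega$ costs $\|\la s\ra^{\beta-1}g\|_{H^1}$. Also $|V\omega'|\lesssim\omega$. Weighted energy estimates, first with $\beta=\frac14$ and then with $\beta=\frac54$, now give $\la s\ra^{5/4}g\in H^\infty$.

For the family \eqref{scaling} we have $\D_h\theta|_{h=1}=t\theta_t+s\kappa$. The function $2\cL\kappa+R$ vanishes at infinity, and by the above its derivative is in $\la s\ra^{-5/4}H^\infty$. By Hardy's inequality it lies in $\la s\ra^{-1/4}H^\infty$, and so do $V\kappa$ and $s\kappa$.
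\end{proof}

\section{Global well-posedness}\label{s:gwp}

In this section we prove global existence together with \eqref{main1} and \eqref{main2}. By symmetry we take $t\ge0$.

\subsection{Overview of the proof}
We assume on an interval $[0,T]$ that
\begin{equation}\label{boot}
\|\theta(t)\|_{L^\infty}+\la t\ra^{1/2}B(t)\le K_0\eps,
\end{equation}
where $K_0$ is large and $K_0\eps\ll1$. We will prove the same bound with an absolute constant. Implicit constants below do not depend on $K_0$. There are four steps.

1. The energy estimates show that, at each time, $\theta$ solves the self-similar profile equation with a small error.

2. This equation confines the oscillations of $\theta$ near each point to one frequency. It follows that the square function is controlled by the H\"older seminorm.

3. Where that frequency is large, $q$ and $R$ split into periodic parts, which cancel by parity, and a strain whose negative part is integrable along rays.

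4. A maximum principle then bounds the H\"older seminorm with no loss.

We fix $\delta=\frac1{50}$ and $\eta=\frac1{1000}$.

\subsection{Energy estimates}
Let $n=S\varphi\,\cos\theta$ be the normal variation of the family \eqref{scaling}, and let $s=0$ correspond to $x=0$ at time zero. With $v_0=x\varphi_0'-\varphi_0$, we have
\[
\varphi_0'(x)-m=\frac{v_0(x)}x-\int_x^\infty\frac{v_0(x')}{x'^2}\,dx',\qquad x\ge1,
\]
and similarly for $x\le-1$. Hence $\|\theta_0-\theta_*\|_{H^{201}}+\|n(0)\|_{L^2}\lesssim\eps$. Propositions~\ref{p:L2} and~\ref{p:Hj} give
\begin{equation}\label{energy}
\|\kappa\|_{H^{200}}+\|n\|_{L^2}\lesssim\eps\la t\ra^{CK_0^2\eps^2}\le\eps\la t\ra^\eta.
\end{equation}
Together with \eqref{fL2}, this improves \eqref{boot} for $t\le1$. From now on $t\ge1$.

\subsection{Vector field bounds}
By \eqref{variation}, we have $t\theta_t+s\kappa=n_s+b\kappa$. Put $b_0(t)=b(t,0)$, so that $|b-b_0|\le\|\kappa\|_{L^2}\|n\|_{L^2}$, and define
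\begin{equation}\label{pdef}
p=V-\frac{s-b_0}t+2\log t,\qquad \mathsf e=n_s+(b-b_0)\kappa.
\end{equation}
Since $tp_s=tq-1$ is close to $-1$, the function $p$ has a unique zero $s_c(t)$.

\emph{In this subsection and the next we fix $t$ and use the variable $\sigma=(s-s_c)/t$.} Primes, norms, multipliers, and $q$, $R$, $\cB$ all refer to $\sigma$. Substituting \eqref{angle} for $\theta_t$, we obtain
\begin{equation}\label{profile}
(2\cL-p)\theta'=-R(\theta)+\mathsf e,\qquad p'=q(\theta)-1,\qquad p(0)=0.
\end{equation}
Here $\cB(\theta)\le K_0^2\eps^2$, so we may assume $|p'+1|\le\frac1{10}$. We call $k(\sigma)=e^{p(\sigma)/2}$ the local frequency, and we set
\[
A=\eps+[\theta]_{1/2}\ll1.
\]
From \eqref{energy} we obtain
\begin{align}
\|P_{\le\mu}\mathsf e\|_{L^2}&\lesssim\eps\big(\mu t^{-\frac32+\eta}+t^{-\frac12+3\eta}\big)\lesssim\eps\mu^{-\frac12+\delta},&&1\le\mu\lesssim t^{1.01},\label{err}\\
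\|P_\mu\theta\|_{L^\infty}&\lesssim\eps t^\eta(\mu/t)^{-200}\lesssim\eps\mu^{-\frac32},&&\mu\ge t^{1.01}.\label{high}
\end{align}

The low frequencies obey bounds with no loss.

\begin{lemma}\label{l:low}
We have $\|\theta-\theta_*\|_{L^2}+\|\sigma P_{\le1}\theta'\|_{L^2}\lesssim\eps$. In particular $\|\theta\|_{L^\infty}\lesssim A$.
\end{lemma}

\begin{proof}
Let $f=\theta-\theta_*(\sigma)$. We have $\int f\,(2\cL-p)f'=\frac12\int p'f^2$. Pairing \eqref{profile} with $f$ therefore gives
\[
\|f\|_{L^2}^2\lesssim(|m|+\|R\|_{L^2})\|f\|_{L^2}+|\la\mathsf e,f\ra|.
\]
Integrating by parts in the term $n_s$ and using \eqref{energy},
\[
|\la\mathsf e,f\ra|\lesssim\eps^2t^{-1+2\eta}+\eps t^{-\frac12+3\eta}\|f\|_{L^2}.
\]
With \eqref{Rbounds} this proves $\|f\|_{L^2}\lesssim\eps$. Next,
\[
pP_{\le1}\theta'=2\cL P_{\le1}\theta'-[P_{\le1},p]\theta'+P_{\le1}(R-\mathsf e).
\]
Each term on the right is $O(\eps)$ in $L^2$, by the bound on $f$, \eqref{comm}, \eqref{Rbounds} and \eqref{err}.
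\end{proof}

For the higher frequencies we freeze $p$ at the point of evaluation.

\begin{lemma}\label{l:frozen}
Let $1\le\mu\lesssim t^{1.01}$, let $\phi$ be a bump symbol, and let $u=\phi(D/\mu)\theta$. Then
\begin{align}
|(2\cL-p)u|&\lesssim A\mu^{-1+\delta},\label{fr1}\\
|u(\sigma)|&\lesssim\frac{A\mu^{-1+\delta}}{|2\log\mu-p(\sigma)|}\qquad\text{if }k(\sigma)\notin[\mu/4,4\mu].\label{fr2}
\end{align}
If $k\approx\mu$ on an interval $I$ with $|I|\le1$, then the positive frequency part $u_+$ satisfies
\begin{equation}\label{fr3}
\int_I|u_+'-iku_+|\,d\sigma\lesssim A\mu^{-\frac12+\delta}|I|^{\frac12}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\sigma_1$ and put $p_1=p(\sigma_1)$, $k_1=k(\sigma_1)$. For any bump symbol $\phi_1$, \eqref{profile}, \eqref{comm} and \eqref{Rbounds} give
\[
\big|\phi_1(D/\mu)(2\cL-p_1)\theta'\big|(\sigma_1)\lesssim A\mu^{-\frac12}+E(\sigma_1),\qquad E=\mu\la\mu\,\cdot\ra^{-2}*|P_{\le2\mu}\mathsf e|.
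\]
By \eqref{err}, $\|E\|_{L^2}\lesssim\eps\mu^{-1/2+\delta}$ and $\|E\|_{L^\infty}\lesssim\eps\mu^\delta$. Let $d=2\log\mu-p_1$. The three estimates follow by taking $\phi_1(\xi)$ to be, respectively,
\[
\frac{\phi(\xi)}\xi,\qquad \frac{d\,\phi(\xi)}{\xi(2\log|\xi|+d)},\qquad 1_{\xi>0}\,\phi(\xi)\frac{\xi-k_1/\mu}{2\xi\log(\mu\xi/k_1)}.\qedhere
\]
\end{proof}

Fix $\sigma_0$ and let $k_0=k(\sigma_0)$. Let $\theta^\sharp$ be the sum of the $P_\nu\theta$ over dyadic $\nu\ge2$ in $[k_0/100,100k_0]$, and let $\theta^\flat=\theta-\theta^\sharp$.

\begin{lemma}\label{l:incr}
If $\sigma$ and $\sigma+y$ lie within distance $4$ of $\sigma_0$, then
\begin{align}
|\theta^\flat(\sigma+y)-\theta^\flat(\sigma)|&\lesssim A|y|^{1-\delta},\label{flat}\\
|\theta(\sigma+y)-\theta(\sigma)|&\lesssim A\big(|y|^{1-\delta}+\min(k_0^{-1/2},k_0^{1/2}|y|)\big).\label{incr}
\end{align}
Consequently $\cB(\theta)\lesssim A^2$.
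\end{lemma}

\begin{proof}
By \eqref{fr2} and \eqref{high}, each dyadic piece of $\theta^\flat$ with $\nu\ge2$ satisfies $|P_\nu\theta|+\nu^{-1}|P_\nu\theta'|\lesssim A\nu^{-1+\delta}$ on this interval. Also $|P_{\le1}\theta'|\lesssim\eps$. Summing gives \eqref{flat}. The boundedly many pieces of $\theta^\sharp$ are estimated by $[\theta]_{1/2}$, which gives \eqref{incr}. To bound $\cB$, use \eqref{incr} for $|y|\le1$ and $|\theta|\lesssim A$ for $|y|>1$.
\end{proof}

\subsection{Bounds for $q$ and $R$}
Throughout this subsection we assume
\begin{equation}\label{resonant}
1\ll\mu\le t^{1.01},\qquad k(\sigma_0)\in[\mu/8,8\mu].
\end{equation}
We use the three lengths
\[
y_0=\mu^{-2/3}\ \ll\ \ell=\mu^{-1/4}\ \ll\ y_1=\mu^{-1/12}.
\]
Let $\zeta(y)$ be a smooth even cutoff on the scale $y_0$, equal to $0$ for $|y|\le y_0$ and to $1$ for $|y|\ge2y_0$. Inserting $1-\zeta$ and $\zeta$ in \eqref{qR} defines $q_\near,R_\near$ and $q_\far,R_\far$. The strain felt by the waves near $\sigma_0$ is the number
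\[
\bar q=q_\far(\sigma_0)=O(A^2).
\]

\begin{lemma}\label{l:model}
Let $|\sigma_1-\sigma_0|\le\ell$. On the interval $|\sigma-\sigma_1|\le2y_0$,
\begin{align*}
\theta&=\text{\rm const}+\theta^\per+O(A\mu^{-\frac12-\frac1{15}}),\\
q&=\bar q+q^\per+O(A^2\mu^{-\frac1{15}}),\\
R&=\text{\rm const}-2\bar q\,\theta+R^\per+O(A^3\mu^{-\frac12-\frac1{15}}).
\end{align*}
The functions $\theta^\per$, $q^\per$, $R^\per$ have period $2\pi/k(\sigma_1)$ and sizes $O(A\mu^{-1/2})$, $O(A^2)$, $O(A^3\mu^{-1/2})$. There is a point about which $\theta^\per$ is even and $q^\per$, $R^\per$ are odd.
\end{lemma}

\begin{proof}
\emph{The angle.} Let $k_1=k(\sigma_1)$ and $\theta^\per=2\re\big(\theta^\sharp_+(\sigma_1)e^{ik_1(\sigma-\sigma_1)}\big)$. For $|\sigma-\sigma_1|\le4y_0$ we have $|k-k_1|\lesssim\mu y_0$. So \eqref{fr3} and \eqref{flat} give
\begin{equation}\label{cos}
|\theta-\theta^\flat(\sigma_1)-\theta^\per|\lesssim A\big(\mu^{\frac12}y_0^2+\mu^{-\frac12+\delta}y_0^{\frac12}+y_0^{1-\delta}\big)\lesssim A\mu^{-\frac58}.
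\end{equation}

\emph{The near parts.} Put $q^\per=q_\near(\theta^\per)$ and $R^\per=R_\near(\theta^\per)$. The kernel in \eqref{qR} is odd, so these functions are odd about a crest of $\theta^\per$. For $|y|\le2y_0$, \eqref{incr} shows that the increments of both $\theta$ and $\theta^\per$ are
\[
O\big(A\mu^{-\frac12}\min(1,\mu|y|)^{1-\delta}\big).
\]
This gives the stated sizes. Interpolating with \eqref{cos}, the difference of the two increments is
\[
O\big(A\mu^{-\frac12-\frac1{10}}\min(1,\mu|y|)^{(1-\delta)/5}\big).
\]
By \eqref{series}, it follows that $q_\near-q^\per=O(A^2\mu^{-1/10})$ and $R_\near-R^\per=O(A^3\mu^{-1/2-1/10})$.

\emph{The far part of $q$.} Let $|\sigma-\sigma_0|\lesssim\ell$. By \eqref{incr}, the range $y_0\le|y|\le y_1$ contributes
\begin{equation}\label{middle}
O\big(A^2(\mu^{-1}y_0^{-1}+y_1^{1-2\delta})\big)=O(A^2\mu^{-\frac1{15}}).
\end{equation}
On $|y|>y_1$ the increments are $O(A|y|^{1/2})$, and they change by $O(A\ell^{1/2})$ when $\sigma$ is replaced by $\sigma_0$. The integral therefore changes by $O(A^2(\ell/y_1)^{1/2})$. Thus $q_\far(\sigma)=\bar q+O(A^2\mu^{-1/15})$.

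\emph{The far part of $R$.} Write $R_\far(\sigma)=\cR(\sigma,\theta(\sigma))$. Here $\cR(\sigma,\vartheta)$ is the same integral, taken in $\sigma'=\sigma+y$, with
\[
a=\theta(\sigma')-\vartheta,\qquad w=\frac1y\int_\sigma^{\sigma'}e^{i(\theta-\vartheta)}.
\]
Let $|\sigma-\sigma_1|\le2y_0$ and $|\vartheta-\theta(\sigma_1)|\lesssim A\mu^{-1/2}$. Between $\sigma$ and $\sigma'$ we have
\[
|\theta-\vartheta|\lesssim\omega(y):=A\big(\mu^{-\frac12}+\min(1,|y|)^{1-\delta}\big).
\]
At fixed $\sigma'$, the quantity $y\D_\sigma w=w-e^{i(\theta(\sigma)-\vartheta)}$ is $O(\omega)$, and its real part is $O(\omega^2)$. Hence
\[
|\D_\sigma\cR|\lesssim\int_{|y|>y_0}\frac{\omega^3}{|y|^3}\,dy\lesssim A^3,\qquad
|\D_\vartheta^2\cR|\lesssim\int_{|y|>y_0}\frac{\omega}{y^2}\,dy\lesssim A\mu^{\frac16}.
\]
At the point $(\sigma_1,\theta(\sigma_1))$, \eqref{dr} and an integration by parts give
\begin{align*}
\D_\vartheta\cR&=\int\zeta\Big(\frac{\cos a\,\re w-\sin a\,\im w}{|w|^3}-1\Big)\frac{dy}{y|y|}\\
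&=-2q_\far(\sigma_1)+\int\zeta'\Big(\frac1r-\frac1{|y|}\Big)dy=-2q_\far(\sigma_1)+O(A^2\mu^{-\frac13}).
\end{align*}
Taylor's formula, with error $O(A^3y_0+A^3\mu^{-5/6})$, completes the proof.
\end{proof}

The strain $\bar q$ decays only like $m^2/\log\mu$, so we need its sign.

\begin{lemma}\label{l:sign}
We have $\bar q\ge-CA^2(\log\mu)^{-3/2}$.
\end{lemma}

\begin{proof}
By \eqref{resonant}, $\sigma_0=-d$ with $d\approx\log\mu$. The range $|y|\le y_1$ is covered by \eqref{middle}. On $I=\{|\sigma-\sigma_0|\le d/2\}$, split $\theta=\theta_1+\theta_2+\theta_3$ into the dyadic frequencies $\nu\le1$, $1<\nu\le\mu^{1/4}$ and $\nu>\mu^{1/4}$.

Lemma~\ref{l:low} gives $\|\theta_1'\|_{L^2(I)}\lesssim\eps/d$. For the pieces of $\theta_2$ we have $p-2\log\nu\gtrsim d$ on $I$, so \eqref{fr2} gives $\|\theta_2\|_{C^{1-\delta}(I)}\lesssim A/d$. Finally $|\theta_3|\lesssim A\mu^{-1/8}$. Using Hardy's inequality for $\theta_1$, we find that the range $y_1<|y|\le d/2$ contributes
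\[
O\big(A^2(d^{-2}+\mu^{-1/4}y_1^{-1})\big)=O(A^2d^{-2}).
\]

For $|y|>d/2$ we compare $\theta$ with the exact corner $\theta_c=\vartheta_0\sgn\sigma$, where $\vartheta_0=\arctan m$. Let $g=\theta-\theta_c$. Then $\|g\|_{L^2}\lesssim\eps$. Integrating $\theta_1'$ from $-\infty$ also shows that $|g(\sigma_0)|\lesssim Ad^{-1/2}$. Hence
\[
|a-a_c|+|w-w_c|\lesssim Ad^{-1/2}+|g(\sigma_0+y)|,
\]
and replacing $\theta$ by $\theta_c$ changes this part of the integral by $O(A^2d^{-3/2})$.

For the corner, the integrand vanishes when $y<d$. When $y>d$,
\[
\sin a_c\,\im w_c=(1-d/y)\sin^22\vartheta_0\ge0.\qedhere
\]
\end{proof}

\subsection{The asymptotic equation for the localized energy}
Fix $0\le\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$, and let $W(\mu)=1+(\log e\mu)^{-1/4}$. In the original variable $s$, for $t^{-1}\le\lambda\le t^{0.01}$, define
\begin{equation}\label{Fdef}
F(t,s_0,\lambda)=W(\mu)(1+\lambda^2)\,\mu\int\frac1{t\ell}\,\chi\Big(\frac{s-s_0}{t\ell}\Big)|P_\lambda\theta|^2\,ds,\qquad \mu=\lambda t,\quad \ell=\mu^{-\frac14}.
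\end{equation}
In this range $1+\lambda^2\lesssim\mu^{1/50}$. In the variable $\sigma$, the integral is $\int Yu^2\,d\sigma$, where $u=P_\mu\theta$ and $Y=\ell^{-1}\chi((\sigma-\sigma_0)/\ell)$.

The modulus $|u_+|$ varies by $O(A\mu^{-1/2-1/10})$ on the support of $Y$. This follows from \eqref{fr3} if $k(\sigma_0)\in[\mu/8,8\mu]$, and from \eqref{fr2} otherwise. Moreover $u_+^2$ has frequencies at least $\mu$. Thus, for any fixed $\chi_1\in C_c^\infty(-1,1)$,
\begin{equation}\label{average}
\int\frac1\ell\chi_1\Big(\frac{\sigma-\sigma_0}\ell\Big)u^2\,d\sigma=2|u_+(\sigma_0)|^2\int\chi_1+O(A^2\mu^{-1-\frac1{10}}).
\end{equation}
In particular,
\begin{equation}\label{Fpoint}
(1+\lambda^2)\mu\,|u(\sigma_0)|^2\lesssim F+A^2\mu^{-\frac1{25}}.
\end{equation}

\begin{proposition}\label{p:transport}
Suppose that \eqref{resonant} holds at $(t,s_0,\lambda)$. Differentiate $F$ at this point in the direction
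\begin{equation}\label{ray}
\dot t=1,\qquad \dot s_0=\frac{s_0-b_0}t-2,\qquad \dot\lambda=-\frac{\bar q}t\lambda.
\end{equation}
Then
\[
t\dot F=\Big((1-\bar q)\frac{\mu W'(\mu)}{W(\mu)}-\Big(4+\frac{2\lambda^2}{1+\lambda^2}\Big)\bar q\Big)F+O(A^2\mu^{-\frac1{25}}).
\]
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the integral in \eqref{Fdef}. We differentiate it using \eqref{angle}, and then pass to the variable $\sigma$. Let $\tilde\psi(\xi)=\xi\psi'(\xi)$. The result is
\begin{equation}\label{dE}
\begin{aligned}
t\dot{\mathcal E}={}&\int Y'(V-\dot s_0)u^2+\la[Y,2\cL\D_\sigma]u,u\ra\\
&-\Big(1+\frac{t\dot\ell}\ell\Big)\int\big((\sigma-\sigma_0)Y\big)'u^2+\int YQ,
\end{aligned}
\end{equation}
where
\[
Q=q\,u^2+2u\big(P_\mu R-[P_\mu,V]\theta'+\bar q\,\tilde\psi(D/\mu)\theta\big).
\]
We call a term negligible if it is $O(A^2\mu^{-1-1/15})$. By \eqref{average}, the integral $\int((\sigma-\sigma_0)Y)'u^2$ is negligible.

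\emph{The flux.} We have $2\cL\D_\sigma u=2\log\mu\,u'+\mathcal Ku$, where $\mathcal K$ is skew-adjoint with a kernel $\mu^2K(\mu\,\cdot)$ and $K$ is Schwartz. Expanding $Y$ to first order gives
\[
\la[Y,2\cL\D_\sigma]u,u\ra=-\int Y'u\,(2\cL+2)u+O\big(\mu^{-1}\|Y''\|_{L^1}\|u\|_{L^\infty}^2\big).
\]
The remainder is negligible. By \eqref{fr1}, replacing $2\cL u$ by $pu$ costs $O(A^2\mu^{-5/4+\delta})$, which is negligible as well.

In \eqref{dE}, the operator $\cL$ is the one in the variable $s$. It differs from the one in $\sigma$ by the constant $-\log t$, so there $2\cL u$ is to be replaced by $(p-2\log t)u$. By \eqref{pdef} and \eqref{ray},
\[
V-\dot s_0-(p-2\log t)-2=\sigma-\sigma_0.
\]
So, up to negligible terms, the first line of \eqref{dE} equals $\int(\sigma-\sigma_0)Y'u^2$, and hence equals $-\mathcal E$.

\emph{The source.} Apply Lemma~\ref{l:model} at a point $\sigma_1$ with $|\sigma_1-\sigma_0|\le\ell$. Let $V^\per$ be a primitive of $q^\per$. It is periodic, and even about the same point as $\theta^\per$. Then
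\[
V=\bar q\sigma+V^\per+V_1,
\]
where $V_1'$ is bounded, and is $O(\mu^{-1/15})$ for $|\sigma-\sigma_1|\le2y_0$. Since $[P_\mu,\sigma]\theta'=\tilde\psi(D/\mu)\theta$, the linear part of $V$ cancels the last term of $Q$.

We estimate the errors in the other commutators by \eqref{comm}. The tails of the kernel of $P_\mu$ beyond distance $y_0$ contribute $O(A\mu^{-10})$. We obtain, for $|\sigma-\sigma_1|\le y_0$,
\[
Q=-3\bar q\,u^2+Q^\per+O(A^2\mu^{-1-\frac1{15}}),
\]
where
\[
Q^\per=q^\per(P_\mu\theta^\per)^2+2P_\mu\theta^\per\big(P_\mu R^\per-[P_\mu,V^\per]\D_\sigma\theta^\per\big).
\]
This function is $O(A^2\mu^{-1})$, periodic and odd. It therefore has mean zero over every period.

Cover the support of $Y$ by consecutive intervals $[\sigma_j,\sigma_j+2\pi/k(\sigma_j)]$, and use $\sigma_1=\sigma_j$ on each. Since $Y$ varies by $O(\mu^{-1}\ell^{-2})$ on each interval, $\int YQ+3\bar q\mathcal E$ is negligible.

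We have shown that $t\dot{\mathcal E}=-(1+3\bar q)\mathcal E$ up to negligible terms. Since $t\dot\mu=(1-\bar q)\mu$ and $1+\lambda^2\lesssim\mu^{1/50}$, the proposition follows.
\end{proof}

\subsection{Closing the bootstrap argument}
Let $\mathcal F(t)$ be the supremum of $F$ over $s_0$ and $\lambda$. It is continuous in $t$ and attained when positive, because $F\to0$ as $|s_0|\to\infty$, locally uniformly in $(t,\lambda)$.

Let $\mu_0$ be a large absolute constant. Lemma~\ref{l:low} and Bernstein's inequality give $\mu\|P_\mu\theta\|_{L^\infty}^2\lesssim\mu^2\eps^2$. We use this for $\mu\le\mu_0$, and \eqref{Fpoint} and \eqref{high} for larger $\mu$. This yields $A^2\lesssim\mu_0^2\eps^2+\mathcal F+A^2\mu_0^{-1/25}$, and so
\begin{equation}\label{AF}
A^2\lesssim\mu_0^2\eps^2+\mathcal F.
\end{equation}

We claim that $\mathcal F<\mu_0^4\eps^2$ on $[1,T]$. This holds at $t=1$. If it fails, consider the first time at which $F(t,s_0,\lambda)=\mu_0^4\eps^2$ for some $(s_0,\lambda)$. At that point $A^2\lesssim F$, with a constant independent of $\mu_0$. Further:
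\begin{itemize}
\item $\mu>\mu_0$, since otherwise $F\lesssim\mu_0^3\eps^2$;
\item $\lambda<t^{0.01}$, since otherwise $F\lesssim\eps^2$ by \eqref{high};
\item $k(\sigma_0)\in[\mu/8,8\mu]$, since otherwise $F\lesssim A^2\mu^{-1/2}$ by \eqref{fr2}.
\end{itemize}
Proposition~\ref{p:transport} and Lemma~\ref{l:sign} now give
\[
t\dot F\le\Big(-\tfrac1{16}(\log e\mu)^{-\frac54}+C(\log\mu)^{-\frac32}+C\mu^{-\frac1{25}}\Big)F<0,
\]
if $\mu_0$ is large enough. So $F$ was larger at a slightly earlier time, a contradiction.

By \eqref{AF} we conclude that $A\lesssim\eps$. We return to the variable $s$. Lemmas~\ref{l:low} and~\ref{l:incr} give $|\theta|\lesssim\eps$ and $\cB(\theta)\lesssim\eps^2/t$. By \eqref{Fpoint} and \eqref{high},
\[
\|P_\lambda\theta\|_{L^\infty}\lesssim\frac\eps{(\lambda t)^{1/2}(1+\lambda)},\qquad\lambda\ge t^{-1}.
\]
Also $|P_{\le1/t}\kappa|\lesssim\eps/t$. Summing gives $\|\kappa\|_{L^\infty}\lesssim\eps t^{-1/2}$.

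This improves \eqref{boot} when $K_0$ is a large absolute constant. By Proposition~\ref{p:lwp} the solution is global. Changing variables from $s$ to $x$ gives \eqref{main1} and \eqref{main2}.

\section{Self-similar asymptotics and corner formation}\label{s:ss}

\subsection{The limiting profile}
For a solution as in Theorem~\ref{t:gwp}, let
\[
\Phi(t,Z)=t^{-1}\varphi\big(t,t(Z+2c\log t)\big),\qquad t\ge1.
\]
Then $t\D_t\Phi=t^{-1}S\varphi$, so \eqref{main1} gives $\|t\D_t\Phi\|_{L^2_Z}\lesssim\eps t^{-3/2+C\eps^2}$. Hence $\Phi(t)$ has a limit $\Phi_m$, and
\begin{equation}\label{conv}
\|\Phi(t)-\Phi_m\|_{L^2}\lesssim\eps t^{-\frac32+C\eps^2}.
\end{equation}
By \eqref{main2}, $\|\Phi_Z\|_{C^{1/2}}\lesssim\eps$. The inequality $\|g'\|_{L^\infty}\lesssim\|g\|_{L^2}^{1/4}[g']_{1/2}^{3/4}$ then gives
\begin{equation}\label{conv2}
\|\Phi_Z(t)-\Phi_m'\|_{L^\infty}\lesssim\eps t^{-\frac13}.
\end{equation}

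The limit depends only on $m$. Indeed, two data with the same $m$ are joined by a segment of data satisfying the hypotheses of Theorem~\ref{t:gwp}. Integrating Proposition~\ref{p:L2} along this segment gives
\[
\|\varphi(t)-\tilde\varphi(t)\|_{L^2}\lesssim\la t\ra^{C\eps^2}\|\varphi_0-\tilde\varphi_0\|_{L^2},
\]
so that $\Phi(t)-\tilde\Phi(t)\to0$. Taking $m$ times a fixed rounding of $|x|$ as data, we find that $\Phi_0=0$ and $\|\Phi_m'\|_{C^{1/2}}\lesssim|m|$.

Now \eqref{conv} and \eqref{conv2} are exactly \eqref{main3} for $t\ge1$. The case $t\le-1$ follows by reflection. This completes the proof of Theorem~\ref{t:gwp}.

\subsection{The equation and the corner}
Let $m\ne0$. By \eqref{conv2}, $\Phi_m'\to\pm m$ at $\pm\infty$. Lemma~\ref{l:low} provides points $Z_c(t)$ with
\[
\|\Phi_Z(t)-m\sgn(Z-Z_c(t))\|_{L^2}\lesssim\eps.
\]
By \eqref{conv2}, these points remain bounded as $t\to\infty$. Hence $\Phi_Z(t)-m\sgn Z$ is bounded in $L^2$, and $\Phi_m'-m\sgn\in L^2$.

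For $t>0$, the solutions $\varphi_{[h]}(t,x)=t\Phi(ht,x/t-2c\log t)$ converge to $\varphi^m$ as $h\to\infty$, and their slopes converge uniformly. We can pass to the limit in \eqref{SQG}. Near $y=0$ the integrand is $O(|y|^{-1/2})$, and by the $L^2$ bound the error made by stopping at a finite $\Lambda$ is $O(\Lambda^{-1/2})$. Both bounds are uniform in large $h$, locally in $(t,x)$. Thus $\varphi^m$ solves \eqref{SQG} for $t>0$, and by reflection for $t<0$.

We have $\Phi_m(Z)=m|Z|+O(\la Z\ra^{1/2})$ and $\Phi'_m\to\pm m$. So \eqref{ss} has the stated limits as $t\to0$.

\subsection{Smoothness}
Along a sequence $t\to\infty$, the functions $\theta$ and $p$ in \eqref{profile} converge locally uniformly, and $\mathsf e\to0$ in distributions. The limit of $\theta$ is the tangent angle of the graph of $\Phi_m$. By \eqref{incr} and dominated convergence, $q$ and $R$ converge too. The limits therefore satisfy
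\begin{equation}\label{exact}
(2\cL-p)\theta'=-R(\theta),\qquad p'=q(\theta)-1,\qquad \cB(\theta)\lesssim m^2.
\end{equation}

The proof of \eqref{fr2} gives the following local statement. If $g\in C^{1/2}(\R)$ and $(2\cL-p)g'$ is $C^{1/2}$ near a point, then $|P_\mu g|\lesssim\mu^{-3/2}$ near that point for all large $\mu$. Hence $g$ is $C^{3/2}$ there. By \eqref{Rbounds}, it follows that $\theta\in C^{3/2}_{\rm loc}$.

Suppose that $\theta\in C^{j+1/2}_{\rm loc}$ for some $j\ge1$. We claim that $R\in C^{j+1/2}_{\rm loc}$ and $q\in C^{j-1/2}_{\rm loc}$. For $|y|\lesssim1$, the increments are locally $O(1)$ in $C^{j+1/2}$ and $O(|y|)$ in $C^{j-1/2}$. So the series \eqref{series} for $R$ and $q$ are $O(y^2)$ in the claimed spaces. The parts $|y|\gtrsim1$, written as integrals in $\sigma'$, are smooth functions of $\sigma$, $\theta(\sigma)$ and $\int_0^\sigma e^{i\theta}$. This proves the claim.

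Differentiating \eqref{exact} $j$ times now gives $(2\cL-p)\D_\sigma^{j+1}\theta\in C^{1/2}_{\rm loc}$. The kernel of $\cL\D_\sigma$ is smooth away from the origin, so the local statement applies to a cutoff of $\D_\sigma^j\theta$. Thus $\theta\in C^{j+3/2}_{\rm loc}$. By induction $\Phi_m\in C^\infty$, and $\varphi^m$ is a classical solution.

Since $m\neq0$, there is $Z_0$ with $\Phi_m''(Z_0)\neq0$. Along $x(t)=t(Z_0+2c\log|t|)$ we have $\varphi^m_{xx}=\Phi_m''(Z_0)/|t|$.

\subsection{The curvature at infinity}\label{s:tail}
Suppose that $\kappa=\theta'\in L^2$. Differentiating \eqref{exact} gives
\[
2\cL\kappa'-(p\kappa)'=-\D_\sigma R,\qquad \|\D_\sigma R\|_{L^2}\lesssim\cB(\theta)\|\kappa\|_{L^2},
\]
where the bound comes from \eqref{Rlip}. We pair this equation with $\kappa$. This is justified by Friedrichs' commutator lemma, since $p$ is Lipschitz. We obtain
\[
\frac12\int(1-q)\kappa^2\,d\sigma\lesssim\cB(\theta)\|\kappa\|_{L^2}^2.
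\]
As $\cB(\theta)$ is small, this forces $\kappa=0$, which is impossible for $m\ne0$. Hence $\Phi_m''\notin L^2$, and the proof of Theorem~\ref{t:corner} is complete.

\end{document}
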